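\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Higher Bruhat orders have growth constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T_d(n)$ be the size of the higher Bruhat order $B(n,d)$, \emph{i.e.,} the number of signotopes of rank $d+1$ on $n$ elements, or of fine tilings of the $d$-dimensional cyclic zonotope with $n$ generators. We prove that $n^{-d}\log T_d(n)$ converges for every $d\geq2$. The proof rests on a gluing theorem for piecewise linear surfaces whose tangent planes are totally positive. It replaces the exact extension theorems for tilings, which fail from dimension four on. We first deduce that tilings of a large cyclic zonotope with a fixed number of edge directions have a limiting entropy and obey a large deviation principle, in every dimension and codimension. We then let the number of directions grow, with an explicit error term.
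\end{abstract}

\maketitle

\section{Introduction}

\subsection{Signotopes and higher Bruhat orders}
A \emph{signotope} of rank $r$ on $[n]$ assigns a sign $s(X)$ to every $r$-subset $X$ of $[n]$, subject to one rule: for every $Y=\{y_1<\dots<y_{r+1}\}$, the sequence
\[s(Y\setminus\{y_1\}),\ \dots,\ s(Y\setminus\{y_{r+1}\})\]
changes sign at most once. Signotopes of rank $2$ are permutations, and those of rank $3$ are simple marked arrangements of pseudolines \cite{FW01}. Signotopes of rank $d+1$ are the elements of the \emph{higher Bruhat order} $B(n,d)$ of Manin and Schechtman \cite{MS,Zi}. They also encode the fine zonotopal tilings of the cyclic zonotope with $n$ generators in $\R^d$ \cite{KV,Th}; see \cite{DKK} for a survey. We write $T_d(n)$ for their number. The order of magnitude of its logarithm is known.

\begin{theorem}[\cite{Kn} for $d=2$, \cite{Ba} in general; see also \cite{BFS}]\label{thm:known}
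For every fixed $d\geq 2$ we have $\log T_d(n)=\Theta(n^d)$.
\end{theorem}

Much effort has gone into the implied constants, especially for pseudolines, where the problem goes back to Knuth \cite{Kn}. For instance, $0.2721\,n^2\leq\log_2T_2(n)\leq0.6571\,n^2$ for large $n$ \cite{CDFS,FV}. Such bounds leave open whether there is a leading constant at all. We know of no published proof, for any $d\geq2$, that $n^{-d}\log T_d(n)$ converges.

\subsection{Entropy of tilings with a fixed boundary}
The model for results of this kind is the variational principle of Cohn, Kenyon and Propp \cite{CKP} for domino and lozenge tilings; see \cite{Sh} for general gradient models. One cuts a large tiling into pieces on which its height function is almost affine, and then reassembles independently chosen pieces into a tiling. The second step needs an extension theorem. For a real-valued height function it comes from taking maxima and minima.

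A tiling in $\R^d$ with $m$ edge directions has a height function with $m-d$ independent components, and the constraints on it involve minors of its derivative. Maxima and minima do not respect these constraints. In low dimension there is a substitute. A $d$-dimensional tiling can be swept by a chain in $B(n,d-1)$, and for $d\leq3$ any two nested slices are joined by such a chain \cite{FW00}. Ziegler \cite{Zi} showed that this is false in $B(8,3)$. So in dimension four the region between two nested slices may have no tiling.

There is a second difficulty. In $T_d(n)$ the number of directions grows with the size of the tiling. This regime was studied for $d=2$, heuristically and numerically, in \cite{DWMB}.

\subsection{Main tool: gluing totally positive surfaces}
We do the gluing outside the class of tilings. A tiling lifts to a surface in $\R^m$. A totally positive matrix close to the identity turns this surface into one whose tangent planes have strictly positive Pl\"ucker coordinates. In Section~\ref{sec:glue} we show that two such surfaces at distance $\kappa$ can be joined across a layer of width $O(\kappa)$.

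The proof is an induction on the dimension. The passage from one surface to the other is confined to sparse parallel slabs. Inside the slabs we add a steep term that forces positivity, and between them we pay it back slowly. The construction resembles the corrugations of convex integration \cite{Gr}.

We return to tilings by intersecting the glued surface with a grid, as in de Bruijn's dual method \cite{dB} and the deformation theorem of Federer and Fleming \cite{FF}. This damages the original pieces, but only at a small proportion of their tiles.

\subsection{Main results: large deviations and the growth constant}
In Section~\ref{sec:entropy} we fix $m>d$ directions and dilate the zonotope by a large factor $\ell$. We prove that the logarithm of the number of tilings, divided by $\ell^d$, converges. We also prove a large deviation principle for the shape of a uniform tiling (Theorem~\ref{thm:ldp}).

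In Section~\ref{sec:merge} we show that grouping $n$ directions into $m$ bundles of parallel ones loses little entropy. Combining the two facts in Section~\ref{sec:final}, we obtain our main result (Theorem~\ref{thm:main}): \emph{for every $d\geq2$ there is a constant $c_d\in(0,\infty)$ such that}
\[T_d(n)=\exp\big((c_d+o(1))\,n^d\big).\]
Moreover, $c_d$ is within $2\log(edm)/m$ of the normalized entropy of the zonotope with $m$ directions and equal sides.

\subsection{Further questions}
\begin{itemize}
\item We do not determine $c_d$, and we do not prove that the entropy of Theorem~\ref{thm:ldp} has a unique maximizer. Uniqueness would give a deterministic limit shape.
\item The proof uses the cyclic structure in an essential way, for instance in Lemma~\ref{lem:steep}. It does not cover tilings of arbitrary zonotopes, or the number of all oriented matroids of a given rank.
\end{itemize}

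\subsection*{Notation}
We put $\N=\{1,2,\dots\}$ and $[n]=\{1,\dots,n\}$. Logarithms are natural unless a base is shown. We write $|\cdot|$ for the supremum norm, $\|\cdot\|$ for the associated operator norm, and $\#$ for cardinality. The standard basis vectors are $\be_i$, and $x_I=(x_i)_{i\in I}$.

A rectangular matrix is \emph{positive} if all its maximal minors are positive. A map is \emph{PL} if it is continuous and affine on each simplex of a locally finite triangulation of its domain. Its \emph{slopes} are its derivatives on the full-dimensional simplices. We assume $d\geq2$ and $m>d$, except in the induction of Section~\ref{sec:gluing}.

\section{Stepped surfaces}\label{sec:surfaces}

Let $a\in\N^m$ and $Q_a=\prod_i[0,a_i]$. For $x\in\Z^m$ and $I\subseteq[m]$, the \emph{face} $(x,I)$ is the cube $x+\sum_{i\in I}[0,1]\be_i$. It is oriented by the increasing order on its set of \emph{directions} $I$. A \emph{tile} is a $d$-dimensional face contained in $Q_a$, and a \emph{chain} is an integer combination of tiles. For $i\notin J$ put $\sgn_J(i)=(-1)^{\#\{j\in J:\,j<i\}}$. Then
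\[\partial(x,I)=\sum_{i\in I}\sgn_{I\setminus i}(i)\,\big((x+\be_i,I\setminus i)-(x,I\setminus i)\big).\]

A \emph{line} is specified by a set $J$ of $d-1$ directions and by integers $0\leq x_j<a_j$ for $j\in J$. We view it as a directed graph. Its vertices are the faces $(x,J)$ in $Q_a$ with the given $x_J$, and its edges are the tiles $(x,J\cup i)$ with the given $x_J$. Such an edge points from $x$ to $x+\be_i$ if $\sgn_J(i)=1$, and the other way otherwise. This is an acyclic orientation of a grid, with one source and one sink at opposite corners. The \emph{rim} of $Q_a$ is the union of the sources and sinks of all lines.

\begin{definition}
A \emph{stepped surface} in $Q_a$ is a set of tiles that forms, on every line, a single directed path from the source to the sink. We denote the set of stepped surfaces by $\T(a)$.
\end{definition}

We regard a stepped surface also as a chain and as a subset of $\R^m$. All elements of $\T(a)$ have the same boundary, namely the sum of the sinks minus the sum of the sources.

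\begin{lemma}\label{lem:flow}
Let $c$ be a chain with non-negative coefficients whose boundary is supported on the rim. There is an integer $\mu$ such that, for all $I$ and $x_I$, the coefficients of the tiles $(x,I)$ with this $x_I$ sum to $\mu$. The chain is a stepped surface if and only if $\mu=1$.
\end{lemma}

\begin{proof}
On each line, $c$ is a non-negative integer flow that is conserved away from the source and the sink. So it is a sum of directed paths from source to sink, say $\mu(J,x_J)$ of them. Each path has exactly one edge of direction $i$ with a given value of $x_i$. Hence the sum attached to $(I,x_I)$ equals $\mu(J,x_J)$ for every $(d-1)$-subset $J$ of $I$. Any $(I,x_I)$ can be changed into any other by replacing one pair $(i,x_i)$ at a time, so all these numbers coincide.
\end{proof}

In particular a stepped surface has exactly one tile for each $(I,x_I)$.

\begin{lemma}\label{lem:graph}
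Let $V$ be a positive $d\times m$ matrix and $Z=V(Q_a)$. The rim equals $Q_a\cap V^{-1}(\partial Z)$. A set $S$ of tiles is a stepped surface if and only if $V$ maps its union bijectively onto $Z$. In that case the inverse $h_S:Z\to Q_a$ is PL and $\Lambda$-Lipschitz, where $\Lambda$ depends only on $V$, and its slopes have non-negative maximal minors.
\end{lemma}

\begin{proof}
Let $V_J$ be the submatrix of $V$ with columns in $J$. For $\#J=d-1$ and $i\notin J$, the sign of $\det(V\be_i,V_J)$ is $\sgn_J(i)$. So $x\mapsto\det(Vx,V_J)$ increases along the edges of the lines with directions $J$. Its extreme values on $Q_a$ are attained exactly on their sources and sinks. Every facet of $Z$ is parallel to the span of some $V_J$, and the first claim follows.

Let $S\in\T(a)$. A $(d-1)$-face not in the rim belongs either to no tile of $S$, or to two tiles whose images lie on opposite sides of its image. Hence the number of images of tiles covering a generic point of $Z$ is constant. Their total volume is $\sum_I\det(V_I)\prod_{i\in I}a_i$, which is the volume of $Z$ \cite{Shep}. So the constant is $1$.

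A generic segment in $Z$ therefore passes from the image of each tile to the image of a tile sharing a facet with it. Thus the inverse of $V$, defined almost everywhere, is Lipschitz with constant $\Lambda=\max_I\|V_I^{-1}\|$. It extends to $Z$, and the image of the extension is the union of $S$. On a tile with directions $I$, the only non-zero maximal minor of its slope is $1/\det V_I$.

Conversely, suppose that $V$ maps the union of $S$ bijectively, hence homeomorphically, onto $Z$. Then every facet of a tile that is not in the rim belongs to exactly two tiles, one on each side. So Lemma~\ref{lem:flow} applies, and comparing volumes gives $\mu=1$.
\end{proof}

For $a=(1,\dots,1)\in\N^n$, the sets in Lemma~\ref{lem:graph} are the fine zonotopal tilings of the cyclic zonotope. These are in bijection with $B(n,d)$ \cite{KV,Th,DKK}. Writing $\ell^{\times m}=(\ell,\dots,\ell)\in\N^m$, we get
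\begin{equation}\label{eq:ident}
T_d(n)=\#\T(1^{\times n}).
\end{equation}

We will count surfaces by exploring them. For a non-empty open convex set $\Omega\subseteq Z$, let $S|_\Omega$ be the set of tiles of $S$ whose image under $V$ meets $\Omega$.

\begin{lemma}\label{lem:explore}
Starting from any non-empty subset $B$ of $S|_\Omega$, one can recover $S|_\Omega$ by asking one question for each missing tile. Each question has the form ``what is the direction of the edge of $S$ that leaves (or enters) the face $(x,J)$?'' and is determined by $\Omega$, $B$ and the previous answers. In particular, at most $m^u$ sets of the form $S|_\Omega$ consist of $B$ and at most $u$ further tiles.
\end{lemma}

\begin{proof}
Call a $(d-1)$-face \emph{exposed} if its image meets $\Omega$ and it belongs to exactly one known tile. An exposed face is not in the rim, so it belongs to a second tile of $S|_\Omega$. We ask about the lexicographically first exposed face, and the answer identifies this tile. If no face is exposed, we are done, because the images of any two tiles of $S|_\Omega$ are joined by a generic segment in $\Omega$. Finally, a decision tree with at most $m$ answers per question has at most $m^u$ leaves of depth at most $u$.
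\end{proof}

\section{Merging directions}\label{sec:merge}

Let $a\in\N^{m+1}$. Let $\pi:\R^{m+1}\to\R^m$ replace the coordinates $i$ and $i+1$ by their sum, and put $a'=\pi(a)$. A tile of $Q_a$ is \emph{degenerate} if it has both directions $i$ and $i+1$. The map $\pi$ collapses degenerate tiles. It sends the other tiles to tiles, preserving orientations.

\begin{lemma}\label{lem:onto}
Taking the images of the non-degenerate tiles defines a surjection $\pi:\T(a)\to\T(a')$.
\end{lemma}

\begin{proof}
We first check that $\pi$ maps the rim into the rim. Take a Vandermonde matrix $V$ with nodes $t_1<\dots<t_{m+1}$. By Lemma~\ref{lem:graph}, a point $x$ of the rim maximizes $\langle\xi,V\cdot\rangle$ on $Q_a$ for some unit vector $\xi$. Let $t_{i+1}$ tend to $t_i$. Then $V\to V'\pi$, where $V'$ is a Vandermonde matrix with $m$ nodes. Passing to a limit point of the vectors $\xi$, we see that $V'\pi(x)\in\partial V'(Q_{a'})$, as required.

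The push-forward of chains commutes with $\partial$, so Lemma~\ref{lem:flow} applies to $\pi(S)$. A set $I$ of directions that avoids the merged one shows that $\mu=1$. Thus $\pi(S)\in\T(a')$.

For surjectivity, let $\iota:Q_{a'}\to Q_a$ replace the merged coordinate $z$ by $(\min(z,a_i),\max(z-a_i,0))$. It is a right inverse of $\pi$. It sends faces to faces, preserving orientations, and commutes with $\partial$.

We claim that some $S_0\in\T(a)$ contains $\iota\pi(S_0)$. For each $j$ choose $a_j$ generic real numbers $\lambda$, and consider the hyperplanes $\{p:p(t_j)=\lambda\}$ in the space of polynomials of degree less than $d$. A vertex $p$ of this arrangement gives a tile $(x,I)$. Here $I$ lists the nodes of the hyperplanes through $p$, and $x_j$ counts the numbers chosen for $j$ that are smaller than $p(t_j)$. An intersection of $d-1$ hyperplanes with nodes in $J$ is parallel to the polynomial $\prod_{j\in J}(t_j-X)$, whose sign at $t_k$ is $\sgn_J(k)$. So these tiles form a stepped surface $S_0$.

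Take all the numbers chosen for $i$ smaller than all those chosen for $i+1$, and take $t_{i+1}$ very close to $t_i$. The vertices that give non-degenerate tiles stay bounded as $t_{i+1}\to t_i$, so at these vertices $p(t_i)$ and $p(t_{i+1})$ are very close. Hence the non-degenerate tiles lie in the image of $\iota$, which proves the claim.

Now let $S'\in\T(a')$. The chain $S_0-\iota\pi(S_0)+\iota(S')$ is non-negative and has the same boundary as $S_0$. So it is a stepped surface, and $\pi$ maps it to $S'$.
\end{proof}

\begin{lemma}\label{lem:fibre}
Let $n=\sum_ja_j$. Suppose that $a_{i+1}=1$ and that $a_i<\ell\leq n$ for an integer $\ell$. Then every $S'\in\T(a')$ has at most $n\,(edn/\ell)^{2\ell n^{d-2}}$ preimages.
\end{lemma}

\begin{proof}
Let $\pi(S)=S'$. Call a tile of $S$, or a line, \emph{special} if its directions include $i+1$ but not $i$.

We first show that $S'$ and the special tiles determine $S$. On a line whose directions avoid $i$ and $i+1$, the path of $S$ is obtained from that of $S'$ by deciding which edge has direction $i+1$. That edge is a special tile. Every non-degenerate tile lies on such a line. On a special line, all edges of the path except those of direction $i$ are special tiles, and they determine the path. Every degenerate tile lies on exactly one special line.

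Next we encode the special tiles. Fix one $(I,x_I)$ with $i+1\in I$ and $i\notin I$. The corresponding tile of $S$ is determined by $S'$ and its coordinate $x_i$, which takes at most $n$ values.

Suppose that a special tile is known. Along each of the $d-1$ special lines through it, and in both senses, record the number of consecutive edges of direction $i$ that follow it. This number determines the $(d-1)$-face $F$ reached after these edges. Unless $F$ is the source or the sink, the next edge is a special tile. Its image is the tile of $S'$ on the corresponding side of $\pi(F)$, so it is determined too. In this way we find all special tiles on the special lines through a known one. We then reach all special tiles, by changing one pair $(j,x_j)$ at a time.

There are at most $n^{d-1}$ special tiles and at most $\ell n^{d-2}$ degenerate ones. The number of recorded integers depends only on $a$ and is at most $N=2(d-1)n^{d-1}$. Each degenerate tile is counted at most twice, so their sum is at most $u=2\ell n^{d-2}$. The number of possible records is at most $\binom{N+u}{u}\leq(edn/\ell)^u$.
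\end{proof}

\begin{proposition}\label{prop:merge}
Let $m>d$ and $n=m\ell$. Then
\[\#\T(\ell^{\times m})\ \leq\ T_d(n)\ \leq\ n^n\,(edm)^{2n^d/m}\,\#\T(\ell^{\times m}).\]
\end{proposition}

\begin{proof}
One passes from $1^{\times n}$ to $\ell^{\times m}$ by $n-m$ merges of the kind considered in Lemma~\ref{lem:fibre}. Apply \eqref{eq:ident} and Lemmas~\ref{lem:onto} and~\ref{lem:fibre}.
\end{proof}

\section{Gluing and rounding positive surfaces}\label{sec:glue}

\subsection{The gluing theorem}\label{sec:gluing}
Fix $k\geq1$; later $k=m-d$. For $d\geq0$, let $\cP_d$ be the open set of $k\times d$ matrices $F$ such that $\binom{\Id_d}{F}$ is positive. The set $\cP_0$ consists of the empty matrix, whose only minor is $1$.

Write $F=(w,F')$, where $w$ is the first column. The maximal minors of $\binom{\Id_d}{F}$ that use the first row are exactly those of $\binom{\Id_{d-1}}{F'}$. So $F\in\cP_d$ implies $F'\in\cP_{d-1}$. In the other direction, a single steep column serves for many $F'$ at once.

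\begin{lemma}\label{lem:steep}
Let $d\geq1$, let $K\subset\cP_{d-1}$ be compact and let $B>0$. There is $u\in\R^k$ such that $(w,F')\in\cP_d$ whenever $F'\in K$ and $|w-u|\leq B$.
\end{lemma}

\begin{proof}
Index the coordinates of $\R^k$ by $d+1,\dots,d+k$, and put $u_i=(-1)^{d-1}R^i$ with $R$ large. We need only consider minors on rows $I=\{i_1<\dots<i_d\}$ with $i_1\geq2$, and then $i_d\geq d+1$. Expanding along the first column, such a minor equals
\[\sum_{p:\ i_p>d}(-1)^{p-1}\,w_{i_p}\,\Delta_{I\setminus i_p},\]
where the $\Delta$'s are maximal minors of $\binom{\Id_{d-1}}{F'}$. On $K$ they lie between two positive constants. The term $p=d$ is thus positive and of order $R^{i_d}$, while the others are $O(R^{i_d-1})$.
\end{proof}

For $z\in\R^k$ and $c\geq0$, let $[z]_c$ be obtained by truncating each coordinate of $z$ to $[-c,c]$. This is a PL Lipschitz function of $(z,c)$.

\begin{lemma}\label{lem:homotopy}
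For every compact $K\subset\cP_d$ there are a compact $K'\subset\cP_d$ and bounded PL Lipschitz maps
\[\chi:[0,1]\times\R^d\to[0,1],\qquad g:[0,1]\times\R^d\to\R^k,\]
with $\chi(0,\cdot)=0$, $\chi(1,\cdot)=1$ and $g(0,\cdot)=g(1,\cdot)=0$, that have the following property. If $U\subseteq\R^d$ is open and $f_0,f_1:U\to\R^k$ are PL maps with slopes in $K$ and $|f_1-f_0|\leq1$, then for every $s\in[0,1]$ the map
\[F_s=f_0+[f_1-f_0]_{\chi(s,\cdot)}+g(s,\cdot)\]
has slopes in $K'$.
\end{lemma}

Note that $F_0=f_0$ and $F_1=f_1$.

\begin{proof}
We use induction on $d$. For $d=0$ take $\chi(s)=s$ and $g=0$.

Let $d\geq1$ and write $y=(\tau,y')\in\R\times\R^{d-1}$. Deleting the first column of the matrices in $K$ gives a compact set $K_1\subset\cP_{d-1}$. Let $K_1'$, $\chi_1$ and $g_1$ be given by the induction hypothesis for $K_1$.

For a number $P>0$, let $\varphi_s(\tau)$ be the truncation to $[0,1]$ of
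\[s(P+1)-\dist(\tau,2P\Z).\]
Then $\varphi_0=0$, $\varphi_1=1$, and each $\varphi_s$ is $1$-Lipschitz. Put
\[\lambda_s(\tau)=\varphi_s(0)-\varphi_s(\tau)-\min\big\{\varphi_s(0)-\varphi_s(P),\ \tau/P\big\},\qquad0\leq\tau\leq P.\]
This function vanishes at $0$ and at $P$, and we extend it to an odd $2P$-periodic function. It is bounded, PL and Lipschitz in $(s,\tau)$, and $\lambda_0=\lambda_1=0$. For almost every $\tau$,
\begin{equation}\label{eq:lambda}
\big|\lambda_s'(\tau)-\mathbf 1_{\{0<\varphi_s(\tau)<1\}}\big|\leq1/P.
\end{equation}
For a vector $u\in\R^k$, define
\[\chi(s,\tau,y')=\chi_1(\varphi_s(\tau),y'),\qquad g(s,\tau,y')=g_1(\varphi_s(\tau),y')+\lambda_s(\tau)\,u.\]
These maps have the required values at $s=0$ and $s=1$. It remains to choose $u$ and $P$.

For almost every $\tau$, the slices $f_0(\tau,\cdot)$ and $f_1(\tau,\cdot)$ have slopes in $K_1$. Up to an additive constant, $F_s(\tau,\cdot)$ is the map that the induction hypothesis attaches to these slices at time $\varphi_s(\tau)$. So the derivative of $F_s$ in $y'$ lies in $K_1'$ almost everywhere. Since $\varphi_s$ is $1$-Lipschitz, we also have
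\[|\partial_\tau F_s-\lambda_s'(\tau)\,u|\leq B,\]
where $B$ depends on $K$, $\chi_1$ and $g_1$, but not on $u$ or $P$.

Choose $u$ by applying Lemma~\ref{lem:steep} to $K_1'$ and $B+1$. Then choose $P\geq|u|$ so large that the closed $|u|/P$-neighborhood $K_2$ of $K$ lies in $\cP_d$. Where $0<\varphi_s(\tau)<1$, the bound \eqref{eq:lambda} puts the slopes of $F_s$ in the compact set
\[K_3=\{(w,F'):\ |w-u|\leq B+1,\ F'\in K_1'\}\subset\cP_d.\]
Elsewhere $F_s$ equals $f_0+\lambda_su$ or $f_1+\lambda_su$, and \eqref{eq:lambda} puts its slopes in $K_2$. We take $K'=K_2\cup K_3$.
\end{proof}

We glue by letting the time $s$ vary slowly in space.

\begin{proposition}\label{prop:glue}
For every compact $K\subset\cP_d$ there is $C_K\geq1$ with the following property. Let $\kappa>0$, let $U\subseteq\R^d$ be open, and let $f_0,f_1:U\to\R^k$ be PL maps with slopes in $K$ and $|f_1-f_0|\leq\kappa$. Let $s:U\to[0,1]$ be PL and $(C_K\kappa)^{-1}$-Lipschitz. Then there is a PL map $f:U\to\R^k$ with slopes in $\cP_d$ such that
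\[f=f_0\ \text{ on }\{s=0\},\qquad f=f_1\ \text{ on }\{s=1\},\qquad|f-f_0|\leq C_K\kappa.\]
\end{proposition}

\begin{proof}
Rescaling the domain and the range by the same factor, we may assume that $\kappa=1$. Put $f(y)=F_{s(y)}(y)$, with $F_s$ as in Lemma~\ref{lem:homotopy}. The map $(s,y)\mapsto F_s(y)$ is PL. On each of its full-dimensional pieces, the derivative in $y$ lies in $K'$ and the derivative in $s$ is bounded in terms of $K$. These closed pieces cover the graph of the function $s$. So the slopes of $f$ are within $O(1/C_K)$ of $K'$, and they lie in $\cP_d$ if $C_K$ is large. The other claims follow from the formula for $F_s$.
\end{proof}

\subsection{From positive surfaces to stepped surfaces}
Let $Z\subset\R^d$ be a full-dimensional convex polytope. Let $H(y)=(y,f(y))\in\R^m$, where $f:Z\to\R^{m-d}$ is PL with slopes in $\cP_d$. Given $a\in\N^m$ and $w\in\R^m$, the \emph{levels} of coordinate $i$ are the numbers $w_i,w_i+1,\dots,w_i+a_i-1$. For $z\in\R^m$, let $\rho(z)_i$ be the number of these levels that are strictly smaller than $z_i$.

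The \emph{rounding} of $H$ is the set of tiles $(\rho(H(y)),I)$, taken over all $y\in Z$ and all $d$-sets $I$ such that $H_i(y)$ is a level for every $i\in I$. We say that $w$ is \emph{generic} if all these points $y$ are interior to affine pieces of $H$, and if no $H(y)$ has $d+1$ coordinates that are levels. Almost every $w$ is generic.

\begin{lemma}\label{lem:round}
Let $w$ be generic. Suppose that for every $y\in\partial Z$ there are a $(d-1)$-set $J$ and a sign $\varsigma$ such that, for all $i\notin J$,
\[H_i(y)\geq w_i+a_i\ \text{ if }\sgn_J(i)=\varsigma,\qquad H_i(y)\leq w_i-1\ \text{ otherwise}.\]
Then the rounding of $H$ is either empty or an element of $\T(a)$.
\end{lemma}

\begin{proof}
By compactness there is $\xi\in(0,1/2)$ such that no $H(y)$ has $d+1$ coordinates within $\xi$ of levels. Make each coordinate of $\rho$ continuous by interpolating linearly on the $\xi$-neighborhoods of the levels, and call the resulting map $R$. The PL map $R\circ H$ sends $Z$ into the union of the tiles of $Q_a$, and it sends $\partial Z$ into the rim.

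Let $c$ be the push-forward of the oriented polytope $Z$ under $R\circ H$. Its boundary is supported on the rim. So its multiplicity is constant on the interior of each tile, and $c$ is a chain. The center of the tile $(x,I)$ is a regular value. Its preimages are exactly the points $y$ that contribute $(x,I)$ to the rounding. Each counts with sign $+1$, because the slopes of $H$ are positive and the coordinates of $R$ increase near the levels.

Thus $c$ is non-negative, its support is the rounding, and Lemma~\ref{lem:flow} applies. For $I=[d]$ we have $H_I(y)=y$, so at most one point $y$ contributes to each $x_I$. Hence $\mu\leq1$.
\end{proof}

\section{The entropy of a shape}\label{sec:entropy}

\subsection{Statement and plan of the proof}
Fix $m>d$ and $\alpha\in\N^m$. Let $\cK$ be the compact space of non-empty closed subsets of $Q_\alpha$, with the Hausdorff distance. For $\mathcal G\subseteq\cK$ put
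\[N_\ell(\mathcal G)=\#\{S\in\T(\ell\alpha):\ S/\ell\in\mathcal G\}.\]
We write $N_\ell(\Gamma,\delta)$ when $\mathcal G$ is the open ball of radius $\delta$ around $\Gamma$, and we define
\[\Ent(\Gamma)=\lim_{\delta\to0}\ \limsup_{\ell\to\infty}\ \ell^{-d}\log N_\ell(\Gamma,\delta).\]
This function is upper semicontinuous. It is bounded above by Lemma~\ref{lem:explore}, since a surface in $\T(\ell\alpha)$ has $O(\ell^d)$ tiles and there are $O(\ell^m)$ choices for a first tile.

\begin{theorem}\label{thm:ldp}
For every closed $\mathcal F\subseteq\cK$ and every open $\mathcal G\subseteq\cK$,
\[\limsup_{\ell\to\infty}\frac{\log N_\ell(\mathcal F)}{\ell^d}\leq\sup_{\mathcal F}\Ent,\qquad\liminf_{\ell\to\infty}\frac{\log N_\ell(\mathcal G)}{\ell^d}\geq\sup_{\mathcal G}\Ent.\]
In particular $\ell^{-d}\log\#\T(\ell\alpha)$ converges to $\max\Ent$. If $S$ is uniform in $\T(\ell\alpha)$, then $S/\ell$ satisfies a large deviation principle with speed $\ell^d$ and rate function $\max\Ent-\Ent$.
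\end{theorem}

The content of the theorem is that entropy attained along some sequence of sizes is attained at all large sizes.

\begin{proposition}\label{prop:lower}
For all $\Gamma\in\cK$ and $\delta>0$ we have $\liminf_{L\to\infty}L^{-d}\log N_L(\Gamma,\delta)\geq\Ent(\Gamma)$.
\end{proposition}

The proof has three parts.
\begin{itemize}
\item We take one size $\ell$ with many surfaces near $\Gamma$ and cut them into almost flat patches, as in \cite{CKP}.
\item For any much larger $L$, we glue many independently chosen patches into a single positive surface near $L\Gamma$.
\item We round this surface, and show that the patches can be recovered from the rounding with little extra information.
\end{itemize}

We may assume that $E=\Ent(\Gamma)>-\infty$. We choose a small $t>0$, then $\eta>0$ small in terms of $t$, then a large $\ell$, and finally we let $L\to\infty$. The letter $C$ denotes constants depending only on $d$, $m$ and $\alpha$. Constants $C_t$ may also depend on $t$. We put $\beta=(1+|\alpha|)t$.

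\subsection{Cutting into patches}
For $0<q<1$ all minors of the matrix $M=(q^{(i-j)^2})_{i,j\in[m]}$ are positive. This is the classical device for making non-negative minors positive \cite{Pi}. Choose $q$ so that $\|M-\Id\|\leq t$. Let $V$ consist of the first $d$ rows of $M$ and $W$ of the remaining rows. Put $Z=V(Q_\alpha)$, and let $h_S$ and $\Lambda$ be as in Lemma~\ref{lem:graph}.

The set $\Gamma$ is a limit of rescaled stepped surfaces. By the Arzel\`a--Ascoli theorem, it is the image of a $\Lambda$-Lipschitz map $h:Z\to Q_\alpha$ with $Vh(y)=y$, which is a uniform limit of maps $h_S(\ell\,\cdot)/\ell$. Minors of the derivative converge weakly along a uniformly convergent sequence of uniformly Lipschitz maps \cite[Chapter 8]{Da}. So the derivative of $h$ has non-negative maximal minors almost everywhere.

\begin{observation}\label{obs:close}
Let $S\in\T(\ell\alpha)$. If $S/\ell$ lies in the $\delta$-neighborhood of $\Gamma$, then
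\[|h_S(\ell y)/\ell-h(y)|\leq(1+\Lambda\|V\|)\,\delta\qquad\text{for all }y\in Z.\]
Indeed, if $h_S(\ell y)/\ell$ is within $\delta$ of $h(y')$, then $|y-y'|\leq\|V\|\delta$. The same argument with a fixed positive matrix in place of $V$ shows that the Hausdorff distance between $S/\ell$ and $\Gamma$ is at most $C\delta$.
\end{observation}

Let $K$ be the set of matrices $WB$, where $B$ is an $m\times d$ matrix with $VB=\Id$, $\|B\|\leq\Lambda$ and non-negative maximal minors. It is compact. Since $MB=\binom{\Id}{WB}$, the Cauchy--Binet formula gives $K\subset\cP_d$. Put $\varepsilon=\eta/(4C_K)$, with $C_K$ from Proposition~\ref{prop:glue}.

By Rademacher's theorem and the Vitali covering theorem, there are disjoint closed axis-parallel cubes $D_1,\dots,D_p$ in the interior of $Z$, with sides $r_j\leq\eta$, that cover $Z$ up to volume $\eta$ and satisfy
\[|h-A_j|\leq\varepsilon r_j\quad\text{on }D_j.\]
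Here $A_j$ is the affine approximation of $h$ at the center of $D_j$. Thus $VA_j(y)=y$, and we can require that the slope of $WA_j$ lies in $K$. By Observation~\ref{obs:close} there is $\delta_0>0$ such that every $S$ counted by $N_\ell(\Gamma,\delta_0)$ satisfies
\begin{equation}\label{eq:flat}
|h_S(\ell y)/\ell-h(y)|\leq\varepsilon\min_jr_j\qquad\text{for all }y\in Z.
\end{equation}

For a cube $D$, let $D'$ and $D''$ be the concentric open cubes whose sides are $1-3\eta$ and $1-4\eta$ times that of $D$. The $j$-th \emph{patch} of $S\in\T(\ell\alpha)$ is $S|_{\ell D_j''}$. For large $\ell$, the images of its tiles lie in $\ell D_j'$. Comparing volumes, at most $C_t\eta\ell^d$ tiles of $S$ belong to no patch.

Call a tile $(x,I)$ \emph{marginal} if $x_i\notin[4\beta\alpha_i\ell,(1-4\beta)\alpha_i\ell]$ for some $i\in I$. A stepped surface has one tile for each $(I,x_I)$. So for large $\ell$ it has at most $Ct\ell^d$ marginal tiles.

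Now fix a large $\ell$ with $N_\ell(\Gamma,\delta_0)\geq\exp((E-\eta)\ell^d)$. Classify the surfaces counted here by the number of tiles and the number of marginal tiles in each patch. There are at most $(C\ell^d)^{2p}$ classes. Let $\cS$ be a largest class, and let $\cA_j$ be the set of $j$-th patches of its members. Apply Lemma~\ref{lem:explore} to the interior of $\ell Z$, starting from the union of the patches. This gives $\#\cS\leq m^{C_t\eta\ell^d}\prod_j\#\cA_j$, and so
\begin{equation}\label{eq:patches}
\prod_{j=1}^p\#\cA_j\geq\exp\big((E-C_t\eta)\,\ell^d\big).
\end{equation}
For each $j$ and each element of $\cA_j$, we fix one member of $\cS$ having it as $j$-th patch.

\subsection{Assembling a larger surface}
On a cube $D$ of side $r$ there is a PL function with values in $[0,1]$ that is $(\eta r)^{-1}$-Lipschitz, vanishes near $\partial D$ and equals $1$ on $D'$. By the choice of $\varepsilon$, Proposition~\ref{prop:glue} has the following consequence.

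\begin{observation}\label{obs:insert}
Let $f_0,f_1$ be PL maps on $D$ with slopes in $K$ and $|f_1-f_0|\leq4\varepsilon r$. Then there is a PL map with slopes in $\cP_d$ that equals $f_0$ near $\partial D$, equals $f_1$ on $D'$, and stays within $\eta r$ of $f_0$. We say that it is obtained by \emph{inserting} $f_1$ into $f_0$.
\end{observation}

Take any $S_*\in\cS$ and start from the map $Wh_{S_*}(\ell\,\cdot)/\ell$ on $Z$. On each $D_j$ insert $WA_j$. This is allowed by \eqref{eq:flat}, since $\|W\|\leq2$. Dilating the graph of the result by $L$, we get a map $f_*$ on $LZ$ that equals $y\mapsto WLA_j(y/L)$ on $LD_j'$.

Inside each $LD_j'$ place $\nu=\lfloor(1-4\eta)L/\ell\rfloor^d$ translates of $\ell D_j$ with disjoint interiors. We call them the \emph{cells} of type $j$. For a cell $\ell D_j+z$, the vector
\[v=LA_j(y/L)-\ell A_j\big((y-z)/\ell\big)\]
does not depend on $y$, and $Vv=z$. We call it the \emph{shift} of the cell.

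A \emph{configuration} $\omega$ assigns an element of $\cA_j$ to every cell of type $j$, for all $j$. By \eqref{eq:patches}, for large $L$ the number of configurations is at least
\begin{equation}\label{eq:configs}
\exp\big((E-C_t\eta)\,L^d\big).
\end{equation}
The \emph{tiles of $\omega$} are the tiles of its patches, counted once for each cell. By the definition of $\cS$, their number is $\nu$ times the number of tiles in the patches of $S_*$, and the same holds for marginal tiles. Hence $\omega$ has between $L^d/2$ and $CL^d$ tiles, of which at most $CtL^d$ are marginal.

In each cell, let $S\in\cS$ be the surface fixed for the patch that $\omega$ assigns to it, and insert $y\mapsto W(h_S(y-z)+v)$ into $f_*$. This is again allowed by \eqref{eq:flat}. We obtain a PL map $f_\omega$ on $LZ$ with slopes in $\cP_d$. Put $H_\omega(y)=(y,f_\omega(y))$. For each tile $\tau$ of $\omega$, with shift $v$, the image of $H_\omega$ contains $M(\tau+v)$.

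By \eqref{eq:flat} and Observation~\ref{obs:insert}, $|H_\omega(y)-MLh(y/L)|\leq3\eta L\leq tL$. Therefore
\begin{equation}\label{eq:near}
|H_\omega(y)-Lh(y/L)|\leq\beta L\qquad\text{for all }y\in LZ.
\end{equation}

\subsection{Rounding and recovering the patches}
Put $b=\lceil\beta L\rceil+1$ and $L'=L-2b$. We round $H_\omega$ with
\[a=L'\alpha,\qquad w=b\alpha+\theta,\qquad\theta\in(0,1)^m,\]
and denote the rounding by $S_\omega$. If $y\in\partial(LZ)$, then $Lh(y/L)$ lies in the rim of $Q_{L\alpha}$. So \eqref{eq:near} gives the boundary condition of Lemma~\ref{lem:round}.

A tile $(x,I)$ of $\omega$ with shift $v$ is \emph{good} if it is not marginal and every coordinate of $M(x+v)-\theta$ is at distance more than $2t$ from $\Z$. Otherwise it is \emph{bad}. For a uniform $\theta$, the second condition fails with probability at most $4mt$. Averaging over $\theta$ and using Markov's inequality, we can fix $\theta$ so that $w$ is generic for every $\omega$, and so that at least half of the configurations have at most $CtL^d$ bad tiles. We call these configurations \emph{regular}.

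\begin{lemma}\label{lem:good}
Let $L$ be large, and let $\tau=(x,I)$ be a good tile of $\omega$ with shift $v$. Then $S_\omega$ contains the tile $(\rho(M(x+v)),I)$. Moreover, every vertex $x'$ of $\tau$ satisfies
\[\rho(M(x'+v))=\rho(M(x+v))+x'-x.\]
\end{lemma}

\begin{proof}
Let $j$ be the type of the cell and put $\zeta=M(x+v)$. We have $\zeta=H_\omega(y)$ for some $y\in LD_j$, and $x=h_S(y')$ for some $S\in\cS$ and $y'\in\ell D_j$. Since $r_j\leq\eta$, the bounds \eqref{eq:flat} and \eqref{eq:near} give $|\zeta/L-x/\ell|\leq\beta+C_t\eta\leq2\beta$. As $\tau$ is not marginal, $\zeta_i\in[2\beta\alpha_iL,(1-2\beta)\alpha_iL]$ for $i\in I$. So the unique element $\lambda_i$ of $\theta_i+\Z$ in $(\zeta_i,\zeta_i+1)$ is a level.

For $x'\in\tau$, the point $M(x'+v)$ is within $t$ of $\zeta+x'-x$. So its coordinates outside $I$ meet no level as $x'$ varies. For $i\in I$, its $i$-th coordinate meets only the level $\lambda_i$. It is below $\lambda_i$ on the facet $x_i'=x_i$ and above $\lambda_i$ on the opposite facet. This proves the formula for the vertices. By the Poincar\'e--Miranda theorem, some point of $M(\tau+v)$ has $i$-th coordinate $\lambda_i$ for all $i\in I$. That point contributes the required tile.
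\end{proof}

For small $t$ a regular configuration has a good tile. Its rounding is then non-empty, so $S_\omega\in\T(L'\alpha)$ by Lemma~\ref{lem:round}.

\begin{lemma}\label{lem:decode}
At most $\exp\big((\eta+Ct\log(1/t))L^d\big)$ regular configurations have the same rounding.
\end{lemma}

\begin{proof}
Suppose that $S_\omega$ is given. We first specify one tile of the patch in every cell. There are at most $(C\ell^m)^{p\nu}$ ways to do so. This is at most $\exp(\eta L^d)$, because $\ell$ was chosen large after $p$ and $\eta$.

We then go through the cells in a fixed order and recover each patch by Lemma~\ref{lem:explore}. This takes at most $CL^d$ questions in all. Suppose that we are asked for the direction of the edge leaving (or entering) a face $(x',J)$, in a cell with shift $v$. We guess the direction of the edge of $S_\omega$ leaving (or entering) the face $(\rho(M(x'+v)),J)$. There is at most one such edge, and if there is none we guess arbitrarily.

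By Lemma~\ref{lem:good}, the guess is right whenever the tile that we are asked about is good. So there are at most $CtL^d$ wrong guesses. Their positions in the list of questions, together with the right answers, determine $\omega$. The number of possibilities for these data is at most
\[\sum_{u\leq CtL^d}\binom{\lfloor CL^d\rfloor}{u}m^u\leq\exp\big(Ct\log(1/t)\,L^d\big).\qedhere\]
\end{proof}

\subsection{The proof of the large deviation principle}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\omega$ be regular. By \eqref{eq:near}, every point $\rho(H_\omega(y))$ is within $CtL$ of $L\Gamma$. So $S_\omega/L'$ lies in the $Ct$-neighborhood of $\Gamma$. By Observation~\ref{obs:close}, its Hausdorff distance from $\Gamma$ is less than $\delta$ if $t$ is small. Now \eqref{eq:configs} and Lemma~\ref{lem:decode} give, for all large $L$,
\[\log N_{L'}(\Gamma,\delta)\geq\max\Big\{0,\ \big(E-C_t\eta-Ct\log(1/t)\big)L^d-\log2\Big\}.\]
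When $L$ increases by $1$, the number $L'$ increases by at most $1$, and $L'\to\infty$. So $L'$ takes every large value. Since $L\geq L'$, we get
\[\liminf_{L'\to\infty}\frac{\log N_{L'}(\Gamma,\delta)}{(L')^{d}}\geq E-C_t\eta-Ct\log(1/t).\]
Let $\eta\to0$ and then $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
The bound for open sets follows from Proposition~\ref{prop:lower}. Let $\mathcal F$ be closed and let $\gamma>\sup_{\mathcal F}\Ent$. Every $\Gamma\in\mathcal F$ is the center of a ball with $N_\ell(\Gamma,\delta)\leq\exp(\gamma\ell^d)$ for large $\ell$. Finitely many of these balls cover $\mathcal F$, which gives the bound for closed sets. Taking $\mathcal F=\mathcal G=\cK$ gives the limit. Dividing the counts by $\#\T(\ell\alpha)$ gives the large deviation principle.
\end{proof}

\section{The growth constant}\label{sec:final}

By Theorem~\ref{thm:ldp}, for every $m>d$ the limit
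\[c_{d,m}=\lim_{\ell\to\infty}\frac{\log\#\T(\ell^{\times m})}{(m\ell)^d}\]
exists and is finite.

\begin{theorem}\label{thm:main}
For every $d\geq2$, the limit
\[c_d=\lim_{n\to\infty}\frac{\log T_d(n)}{n^d}\]
exists and lies in $(0,\infty)$. Moreover, for every $m>d$,
\[0\leq c_d-c_{d,m}\leq\frac{2\log(edm)}{m}.\]
\end{theorem}

\begin{proof}
A signotope on $[n]$ extends to $[n+1]$ by giving the sign $+$ to all sets that contain $n+1$. So $T_d(n)$ is non-decreasing in $n$. Hence the lower and upper limits of $n^{-d}\log T_d(n)$ can be computed along the multiples of any fixed $m$. Proposition~\ref{prop:merge} gives
\[c_{d,m}\leq\liminf_{n\to\infty}\frac{\log T_d(n)}{n^d}\leq\limsup_{n\to\infty}\frac{\log T_d(n)}{n^d}\leq c_{d,m}+\frac{2\log(edm)}{m}.\]
The two middle terms are finite and do not depend on $m$. Letting $m\to\infty$ shows that they are equal. Their common value is positive by Theorem~\ref{thm:known}.
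\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} M.~Balko. Ramsey numbers and monotone colorings. \emph{J. Combin. Theory Ser. A}, 163:34--58, 2019.

\bibitem{BFS} H.~Bergold, S.~Felsner, and M.~Scheucher. An extension theorem for signotopes. In \emph{39th International Symposium on Computational Geometry}, LIPIcs 258, 2023.

\bibitem{dB} N.~G. de Bruijn. Algebraic theory of Penrose's non-periodic tilings of the plane, I and II. \emph{Indag. Math.}, 43:39--66, 1981.

\bibitem{CKP} H.~Cohn, R.~Kenyon, and J.~Propp. A variational principle for domino tilings. \emph{J. Amer. Math. Soc.}, 14:297--346, 2001.

\bibitem{CDFS} F.~Cort\'es K\"uhnast, J.~Dallant, S.~Felsner, and M.~Scheucher. An improved lower bound on the number of pseudoline arrangements. In \emph{40th International Symposium on Computational Geometry}, LIPIcs 293, 2024.

\bibitem{Da} B.~Dacorogna. \emph{Direct Methods in the Calculus of Variations}. Springer, second edition, 2008.

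\bibitem{DKK} V.~I. Danilov, A.~V. Karzanov, and G.~A. Koshevoy. Cubillages of cyclic zonotopes. \emph{Russian Math. Surveys}, 74:1013--1074, 2019.

\bibitem{DWMB} N.~Destainville, M.~Widom, R.~Mosseri, and F.~Bailly. Random tilings of high symmetry: II. Boundary conditions and numerical studies. \emph{J. Stat. Phys.}, 120, 2005.

\bibitem{FF} H.~Federer and W.~H. Fleming. Normal and integral currents. \emph{Ann. of Math.}, 72:458--520, 1960.

\bibitem{FV} S.~Felsner and P.~Valtr. Coding and counting arrangements of pseudolines. \emph{Discrete Comput. Geom.}, 46:405--416, 2011.

\bibitem{FW00} S.~Felsner and H.~Weil. A theorem on higher Bruhat orders. \emph{Discrete Comput. Geom.}, 23:121--127, 2000.

\bibitem{FW01} S.~Felsner and H.~Weil. Sweeps, arrangements and signotopes. \emph{Discrete Appl. Math.}, 109:67--94, 2001.

\bibitem{Gr} M.~Gromov. \emph{Partial Differential Relations}. Springer, 1986.

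\bibitem{KV} M.~M. Kapranov and V.~A. Voevodsky. Combinatorial-geometric aspects of polycategory theory: pasting schemes and higher Bruhat orders (list of results). \emph{Cahiers Topologie G\'eom. Diff\'erentielle Cat\'eg.}, 32:11--27, 1991.

\bibitem{Kn} D.~E. Knuth. \emph{Axioms and Hulls}. Lecture Notes in Computer Science 606. Springer, 1992.

\bibitem{MS} Yu.~I. Manin and V.~V. Schechtman. Arrangements of hyperplanes, higher braid groups and higher Bruhat orders. \emph{Adv. Stud. Pure Math.}, 17:289--308, 1989.

\bibitem{Pi} A.~Pinkus. \emph{Totally Positive Matrices}. Cambridge University Press, 2010.

\bibitem{Sh} S.~Sheffield. Random surfaces. \emph{Ast\'erisque}, 304, 2005.

\bibitem{Shep} G.~C. Shephard. Combinatorial properties of associated zonotopes. \emph{Canad. J. Math.}, 26:302--321, 1974.

\bibitem{Th} H.~Thomas. Maps between higher Bruhat orders and higher Stasheff--Tamari posets. In \emph{Formal Power Series and Algebraic Combinatorics (FPSAC 2003)}, 2003.

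\bibitem{Zi} G.~M. Ziegler. Higher Bruhat orders and cyclic hyperplane arrangements. \emph{Topology}, 32:259--279, 1993.

\end{thebibliography}

\end{document}
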